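# Non-existence of Probabilistically Strong Leray–Hopf Solutions to the Unforced Navier–Stokes Equations with Additive and Transport Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Navier–Stokes equations on the torus, driven by additive and transport noise and by no other force, in general have no probabilistically strong Leray–Hopf solution, even locally in time. This holds for every non-zero, sufficiently smooth noise and for a set of deterministic initial data that is dense in $H^s$, for any $s<1/2$. The exponent $1/2$ is sharp. For these data, the conditional law of every Leray–Hopf solution given the noise has no atoms. The proof constructs initial data that force all Leray–Hopf solutions to iterate a noisy chaotic map infinitely often near time zero.

## 1 Introduction

This work makes three contributions to the existence theory of the stochastic Navier–Stokes equations. First, we show that probabilistically strong Leray–Hopf solutions need not exist. Second, we show that the Young measures which replace them on a prescribed probability space can be atomless. Third, we prescribe, through the initial datum alone, a discrete dynamical system that every Leray–Hopf solution must follow.

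Compactness yields solutions satisfying the energy inequality, but on a new probability space [9]. Whether solutions can be found as functionals of the given noise is a long-standing question, see [8, p. 84] and [13]. Gess and Lasarzik [11] describe the resulting alternative: one obtains either an analytically weak solution on a new space, or a measure-valued solution on the given one. Theorem 3.1 shows that, in the Leray–Hopf class, this alternative cannot be avoided. No deterministic force is used. The noise is not tailored to the example and may consist of a single Fourier mode.

The second contribution concerns the measure-valued solutions of [11], which are Young measures generated by Galerkin approximations. For our data, every Young measure obtained in this way on the torus is almost surely atomless, and no subsequence of the approximations converges in probability (Corollary 3.2).

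The third contribution is the mechanism. A localized, decaying shear flow at high Reynolds number amplifies a small point stress and emits a point stress proportional to its square. Shear packets at separated scales can therefore iterate $x\mapsto2x^2-1$. A further, weak packet converts the strain of the noise into a Gaussian point stress. Between groups of packets, viscous decay drives every Leray–Hopf solution into the regime where this description is valid. As a result, certain Fourier coefficients $x_n$ of the solution at times $t_n\downarrow0$ satisfy
$$x_n\approx\cos\big(n^5(x_{n+1}+\zeta_n)\big)$$
with independent Gaussian variables $\zeta_n$. No non-anticipating solution of this recursion is a function of the noise.

### Position in the literature

*Compactness and convex integration.* Martingale solutions with the pathwise energy inequality are constructed in [3, 11], following [9]. Convex integration gives probabilistically strong, analytically weak solutions for all $L^2$ data [13], but outside the Leray–Hopf class. For critical data, local strong solutions exist [1].

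*Non-uniqueness in the Leray–Hopf class.* Non-uniqueness with a force is due to Albritton, Brué and Colombo [2], with stochastic versions in [4, 14]. The unforced deterministic case is treated in [16, 15, 5]. The closest work is that of Hou, Qin, Song and Zhang [15]. There, unstable Gaussian swirls pass their time-integrated quadratic stress to the next scale as a point source, which yields an amplitude map $a\mapsto Ka^2$. Our squaring step follows the same principle with a different flow. Related inverse cascades appear in [19, 7], and the idea of circuits made of quadratic gates is Tao's [22]. These works construct particular solutions. Non-uniqueness does not exclude strong solutions, and to exclude them one has to control all solutions.

*Equations without strong solutions.* The model for our recursion is Tsirelson's equation [23]. Chaotic maps iterated across scales are used as models of spontaneous stochasticity in [17].

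*Tools.* We use the tridiagonal structure of Kolmogorov flow [18], Fourier weights that decrease in time as in [6], Fourier splitting [20], and a flow transformation for transport noise as in [12]. No non-uniqueness theorem is used.

### Structure of the article

Section 2 contains the setting and pathwise estimates. In Section 3 we state the main results and deduce them from the recursion. Section 4 treats the shear packets and Section 5 the packet that detects the noise. The initial datum is assembled in Section 6.

## 2 Preliminaries

### 2.1 The Navier–Stokes equations with additive and transport noise

Let $H^s_\sigma$ be the space of real, divergence-free, mean-free $H^s$ fields on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, and $L^2_\sigma=H^0_\sigma$. Put $\mathcal P^\perp=\nabla\Delta^{-1}\operatorname{div}$ and $\mathcal P=1-\mathcal P^\perp$. We consider
$$\mathrm du+\mathcal P[(u\cdot\nabla)u]\,\mathrm dt=\Delta u\,\mathrm dt+\sigma^1\mathrm dW^1+\mathcal P[(\sigma^2\cdot\nabla)u]\circ\mathrm dW^2,\qquad u(0)=u_0. \tag{2.1}$$

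**Assumption 2.1.** $W=(W^1,W^2)$ consists of independent cylindrical Wiener processes on a separable Hilbert space $\mathfrak U$. The Hilbert–Schmidt operators $\sigma^1,\sigma^2\in L_2(\mathfrak U;H^{80}_\sigma)$ are not both zero.

**Definition 2.2 (Leray–Hopf solution).** A Leray–Hopf solution consists of a stochastic basis, an $(\mathcal F_t)$-Wiener process $W$, a stopping time $\mathfrak t>0$ and a progressively measurable process $u$ such that, almost surely:

i) $u\in C_w([0,\mathfrak t];L^2_\sigma)\cap L^2(0,\mathfrak t;H^1)$, and the Itô form of (2.1) holds weakly on $[0,\mathfrak t]$;

ii) for $s=0$ and almost every $s<\mathfrak t$, and for all $t\in[s,\mathfrak t]$,
$$\tfrac12\|u\|_{L^2}^2\Big|_s^t+\int_s^t\|\nabla u\|_{L^2}^2\le\int_s^t\langle u,\sigma^1\mathrm dW^1\rangle+\tfrac12(t-s)\|\sigma^1\|^2_{L_2(\mathfrak U;L^2)}. \tag{2.2}$$

We call such $s$ admissible, and set $u=0$ after $\mathfrak t$. The solution is *probabilistically strong* if $u$ is adapted to the augmented filtration of $W$.

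### 2.2 Notation

We write $(\nabla v)_{ij}=\partial_jv_i$, $(\operatorname{div}F)_i=\sum_j\partial_jF_{ij}$, $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\mathcal D=\mathcal P\operatorname{div}$. The symbol of $\mathcal D$ is Lipschitz, and $\mathcal D(fI)=0$. If $w=\mathcal D\Sigma$, we call $\Sigma$ a *potential* of $w$. Every $w\in L^2_\sigma$ has the potential $\nabla\Delta^{-1}w$.

Working *at scale* $N$ means passing to $N^{-1}u(x/N,t/N^2)$ and $\Sigma(x/N,t/N^2)$ on $(\mathbb R/2\pi N\mathbb Z)^3$. There $\hat f(\xi)=\int fe^{-i\xi\cdot x}\mathrm dx$ for $\xi\in N^{-1}\mathbb Z^3$, and $\int\mathrm d\xi$ means $(2\pi N)^{-3}\sum_\xi$. The *spectrum* of a function $f$ is the support of $\hat f$. For $0\le t\le N^2$ put
$$\|\Sigma\|_t=\sup_\xi(1+\sqrt t|\xi|)^5|\hat\Sigma|,\qquad[F]_t=\sup_\xi(1+\sqrt t|\xi|)^4|\hat F|,\qquad|U|_t=\int(1+\sqrt t|\xi|)^4|\hat U|\,\mathrm d\xi .$$
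For $s<t$ one has, uniformly in $N$,
$$\begin{gathered}[\mathcal D\Sigma]_t\le t^{-1/2}\|\Sigma\|_t,\qquad[FF']_t\le C\min\big(|F|_t,\,t^{-3/2}[F]_t\big)[F']_t,\\ \|e^{(t-s)\Delta}\Sigma\|_t\le C\|\Sigma\|_s,\qquad\|e^{(t-s)\Delta}F\|_t\le C\sqrt{t/(t-s)}\,[F]_s.\end{gathered} \tag{2.3}$$

Let $\hat{\mathsf h}_t=e^{-t|\xi|^2}$. A *point stress* is a potential $S\mathsf h_t$ with $S$ a constant real symmetric matrix. On passing from scale $N$ to scale $N'$, both $S$ and $\|\Sigma\|_t$ are multiplied by $(N'/N)^3$. The quantities $\sqrt t|U|_t$ and $t^{-3/2}\|\Sigma\|_t$ are unchanged.

Let $\mathcal A$ be the Banach algebra of operators $\sum_{h\in\mathbb Z^3}e^{ih\cdot x}m_h(D)$ on $\mathbb T^3$, with matrix symbols and norm $\sup_{h,\xi}\langle h\rangle^{70}|m_h(\xi)|$. Its elements act boundedly in the three norms above and on $H^k$, $|k|\le66$.

### 2.3 Preliminary lemmata

**Lemma 2.3 (Pathwise form).** *Up to a positive stopping time there are $W$-adapted unitary operators $\mathcal U_t$ on $L^2_\sigma$ with the following property. For every Leray–Hopf solution, the process $\mathcal U^*u$, again denoted by $u$, solves almost surely*
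$$\partial_t(u-z)=\Delta u+\mathcal D\big[\mathcal E\nabla u-u\otimes u-\mathcal N(u,u)\big]. \tag{2.4}$$
*Here $z,\mathcal E,\mathcal N$ are $W$-adapted and do not depend on $u$. The bilinear map $\mathcal N$ is the symmetrization of a finite sum of terms $B_0(B_1a\otimes B_2b)$. The quantities $\|z_t\|_{H^{66}}$, $\|\mathcal E_t\|_{\mathcal A}$ and $\prod_i\|B_i\|_{\mathcal A}$ are bounded by an increasing function $\varsigma(t)$, which almost surely equals $t^{1/2-o(1)}$ as $t\downarrow0$. Moreover:*

*i) If $\sigma^2=0$, then $\mathcal E=\mathcal N=0$ and $z=\sigma^1W^1$.*

*ii) Let $\tilde\Gamma=\nabla(\sigma^2W^2)$ and $\Delta\pi=\operatorname{div}\operatorname{div}(u\otimes u)$. Up to the kernel of $\mathcal D$, and up to terms of the same form of size $\varsigma^2$,*
$$\mathcal E\nabla u-\mathcal N(u,u)=\nabla u\,(\tilde\Gamma+\tilde\Gamma^T)+2u\odot\mathcal P^\perp\tilde\Gamma u+(\pi I-u\otimes u)\tilde\Gamma^T .$$

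*iii) Call a solution of (2.4) regular if it lies in $L^\infty H^1\cap L^2H^2$. If $s$ is admissible, $U$ is regular on $[s,t]$ and $\varsigma(t)$ is small, then $w=u-U$ satisfies*
$$\|w(t)\|_{L^2}^2+\int_s^t\|\nabla w\|_{L^2}^2\le\|w(s)\|_{L^2}^2+C\int_s^t|U|_0^2\,\|w\|_{L^2}^2 . \tag{2.5}$$

*Proof.* Put $\eta=\sigma^2W^2$. Its Fourier series converges absolutely in $L^q(\Omega;C^{76})$ for all $q<\infty$. Hence its Stratonovich iterated integrals converge in the projective tensor product. By Kolmogorov's criterion, $\eta$ lifts to a geometric rough path of every Hölder exponent below $1/2$ [10, Ch. 3].

For $\Psi$ near the identity in $C^{72}$ let $M=(\nabla\Psi)^{-1}$ and
$$\Pi_\Psi=M^T\mathcal P^\perp\big(1+\mathcal P^\perp(MM^T-I)\mathcal P^\perp\big)^{-1}\mathcal P^\perp M .$$
By a Neumann series, $\Pi_\Psi$ is a smooth function of $\Psi$ with values in $\mathcal A$, even with the weight $71$ in place of $70$. For volume-preserving $\Psi$, it is $\mathcal P^\perp$ conjugated by composition with $\Psi$. The rough differential equation
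$$\mathrm d\Psi=-\mathrm d\eta(\Psi),\qquad\mathrm dY=-\Pi_\Psi\,(\nabla\mathrm d\eta)(\Psi)\,Y,\qquad(\Psi_0,Y_0)=(\mathrm{id},\mathcal P),$$
has $C^3$ coefficients. It therefore has a unique local solution, which depends continuously on the driver [10, Ch. 8], and
$$M=I+\tilde\Gamma+O(t^{1-o(1)}),\qquad Y=\mathcal P-\mathcal P^\perp\tilde\Gamma\mathcal P+O(t^{1-o(1)}).$$

Set $\mathcal U\varphi=(Y\varphi)\circ\Psi^{-1}$. For solenoidal fields, $\mathcal P(\eta\cdot\nabla\varphi)=\eta\cdot\nabla\varphi-\mathcal P^\perp(\varphi\cdot\nabla\eta)$. So for smooth drivers, $\mathcal U$ is the unitary propagator of $\mathrm d\varphi=\mathcal P(\mathrm d\eta\cdot\nabla\varphi)$. By Wong–Zakai approximation, the same holds for $\eta$ in the Stratonovich sense.

Itô's product rule for $\langle u,\mathcal U\varphi\rangle$ shows that $v=\mathcal U^*u$ and $z=\int\mathcal U^*\sigma^1\mathrm dW^1$ satisfy
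$$\partial_t(v-z)=Y^*\operatorname{div}\big[(\nabla Yv)MM^T-Yv\otimes MYv\big].$$
Since $Y^*\operatorname{div}=\mathcal D\big(1+\nabla\Delta^{-1}(Y^*-\mathcal P)\operatorname{div}\big)$, this has the form (2.4), and i) is clear. Inserting the expansions and using $\tilde\Gamma^T\nabla\pi=\operatorname{div}(\pi\tilde\Gamma^T)$ gives ii).

Finally, $Z=\mathcal Uz$ solves (2.1) without the viscous and convective terms. Combining (2.2) with Itô's formula for $\langle u,Z\rangle$ and $\|Z\|_{L^2}^2$ gives
$$\tfrac12\|u-Z\|_{L^2}^2\Big|_s^t\le\int_s^t\langle\Delta u,u-Z\rangle+\langle u\cdot\nabla u,Z\rangle .$$
This is the energy inequality for (2.4), and it contains no stochastic integral. In (2.4) the viscous term is symmetric and coercive, and the trilinear form is antisymmetric. Serrin's argument [21] thus gives (2.5) path by path. ∎

From now on we argue with a fixed path, at times so small that $\varsigma\le c$. "Solution" refers to (2.4). By (2.5), a Leray–Hopf solution that is regular on some interval coincides with each of its regular continuations.

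If $U$ is a solution, then so is $U+w$, $w=\mathcal D\Sigma$, provided that
$$(\partial_t-\Delta)\Sigma=\mathcal E\nabla w-(2U+w)\odot w-\mathcal N(2U+w,w). \tag{2.6}$$
Since $|\xi|^2\int_0^te^{-(t-s)|\xi|^2/2}\mathrm ds\le2$, the Duhamel integral of $\mathcal E\nabla w$ is bounded in $\|\cdot\|_t$ by $C\varsigma\sup_s\|\Sigma(s)\|_s$.

**Lemma 2.4 (Coarse solutions).** *At scale $1$, let $U_0$ have spectrum in $|\xi|\le\Lambda$ and $|U_0|_0\le M$, where $\Lambda,M\ge1$. For $t\le cM^{-2}$ there is a regular solution with datum $U_0$, and $\int\langle\xi/\Lambda\rangle^{62}|\hat U(t)|\,\mathrm d\xi\le CM$.*

*Let $M=\Lambda$, and let $\bar U$ be the solution without noise. Then $|U-\bar U-z|_{\Lambda^{-2}}$ is at most $C\Lambda^3t$, and at most $C\Lambda^2t\,\varsigma(t)$ if $\sigma^2=0$.*

*Proof.* Apply the contraction principle in the algebra norm $\int\langle\xi/\Lambda\rangle^{62}\sup_t|\hat U|\,\mathrm d\xi$. For $\sigma^2=0$ it also gives $U-\bar U=O(\varsigma)$ in this norm. For the last assertion, integrate the difference of the two equations in time. ∎

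**Lemma 2.5 (Transfer).** *Let $U$ be regular on $[s,t]$, $s>0$, and assume*
$$\vartheta:=\sqrt t\sup_{s\le r\le t}|U(r)|_r+s^{-3/2}\|\Sigma_0\|_s+\varsigma\le c .$$
*Then the regular solution starting at time $s$ from $U(s)+\mathcal D\Sigma_0$ exists up to time $t$. There it equals $U(t)+\mathcal D\Sigma$, where $\|\Sigma-e^{(t-s)\Delta}\Sigma_0\|_t\le C\vartheta\|\Sigma_0\|_s$.*

*Proof.* Solve (2.6) by contraction in $\sup_r\|\Sigma(r)\|_r$, using (2.3). The integrals of $\sqrt{t/(t-r)}$ against $r^{-1/2}$ and $r^{-5/2}$ over $[s,t]$ are at most $C\sqrt t$ and $Cs^{-3/2}$. ∎

The next lemma gives control of all Leray–Hopf solutions.

**Lemma 2.6 (Capture).** *Let $D$ be large, $T_*=D^{10}$, and work at a scale $N\ge2\sqrt{T_*}$. On $[0,4T_*]$ let $u$ be a Leray–Hopf solution and $U$ a regular solution with $\sqrt{T_*}\sup_t|U(t)|_{T_*}\le c$. Suppose that $w=u-U$ satisfies $\|w(0)\|_{L^2}^2\le D$ and $|\hat w(0,\xi)|\le D|\xi|$. Then $u$ is regular on $[2T_*,4T_*]$, and $w(4T_*)=\mathcal D\Sigma$ with $\|\Sigma\|_{4T_*}\le CD^4$.*

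*Proof.* Let $I(t)=D+\int_0^t\|w\|_{L^2}^2$. Let $m(t)$ be the supremum of $|\hat w(s,\xi)|/|\xi|$ over $s\le t$ and $\xi\ne0$, which is finite on the torus. Duhamel's formula gives $m\le CI+C(c+\varsigma)m$, so $m\le CI$.

Let $y(t)=\sup_{[t,4T_*]}\|w\|_{L^2}^2$. For admissible $s$, (2.5) bounds both $y(s)$ and $\int_s^{4T_*}\|\nabla w\|_{L^2}^2$ by $2\|w(s)\|_{L^2}^2$. Split the frequencies at $C_0t^{-1/2}$, with $C_0$ large, and average over $s\in[t,2t]$. This yields
$$y(2t)\le\tfrac18y(t)+Ct^{-5/2}I(2t)^2 .$$
Starting from $I\le CDt$ for $t\ge1$, we obtain in turn
$$y\le CD^2t^{-1/2},\quad I\le CD^2t^{1/2},\quad y\le CD^4t^{-3/2},\quad I\le CD^4,\quad y\le CD^8t^{-5/2}.$$

Rescale so that $T_*=1$. Then $m\le CD^{-11}$, and $\|w(s)\|_{H^1}\le CD^{-11}$ for some admissible $s\in[1,2]$. By the small-data theory in $H^1$ and (2.5), $u$ is regular on $[s,4]$. Parabolic smoothing gives $\|w\|_{H^4}\le CD^{-11}$ on $[3,4]$.

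On $[3,4]$, regard (2.6) as a linear equation whose source is quadratic in $w$, hence of size $C\|w\|_{H^4}^2$ in $[\,\cdot\,]_1$. Estimating in the norms $\|\cdot\|_{t-3}$ gives $\|\Sigma(4)\|_4\le CD^{-11}$. Scaling back multiplies this by $D^{15}$. ∎

## 3 Main results for the stochastic Navier–Stokes equations

**Theorem 3.1 (Non-existence of probabilistically strong solutions).** *Let Assumption 2.1 hold and let $0\le s<1/2$. There is a dense set of $u_0\in H^s_\sigma$ with the following property. For every Leray–Hopf solution with datum $u_0$ and every $t>0$, the conditional law of $u\in L^2(0,t;L^2_\sigma)$ given $\mathcal F_0\vee\sigma(W)$ almost surely has no atoms. In particular, there is no probabilistically strong Leray–Hopf solution with datum $u_0$.*

**Corollary 3.2 (Young measures).** *Let $u_0$ be as in Theorem 3.1. Let $u^k$ be $\sigma(W)$-measurable random elements of $L^2(0,T;L^2_\sigma)$ such that $(W,u^k)$ converges in law to a Leray–Hopf solution with datum $u_0$. Then the Young measure generated by $(u^k)$ on the original probability space is almost surely atomless. No subsequence of $(u^k)$ converges in probability.*

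*Proof.* Convergence in law with a fixed first marginal is stable convergence. So the Young measure is the conditional law of the limit given $W$. Convergence in probability would make it a Dirac mass. ∎

**Remark 3.3.** For $u_0\in H^{1/2}_\sigma$ a local probabilistically strong solution exists, see [1]. Thus the range of $s$ is sharp. The exponent $80$ is not optimized. We do not treat domains with boundary, and we make no claim about smooth data.

Theorem 3.1 follows from the next result, which is proved in Section 6.

**Theorem 3.4 (The recursion).** *Let Assumption 2.1 hold and let $0\le s<1/2$. Every trigonometric polynomial $\bar u_0\in H^s_\sigma$ is an $H^s$-limit of data $u_0$ for which there exist*

- *deterministic times $t_n\downarrow0$ and measurable maps $X_n$,*
- *centred Gaussian variables $\zeta_n$ of variance at least $1/2$, depending only on the increments of $W$ on $[t_{n+1},t_n]$,*

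*with the following property. For every Leray–Hopf solution with datum $u_0$, the real variables $x_n=X_n(W|_{[0,t_n]},u(t_n))$ satisfy, almost surely for all large $n$,*
$$\big|x_n-\cos\big(n^5(x_{n+1}+\zeta_n)\big)\big|\le n^{-10}. \tag{3.1}$$

*Proof of Theorem 3.1.* *Step 1: Anti-concentration.* Suppose that $\Theta$ has a bounded density modulo $2\pi$, $|R|\ge1$ and $a\in\mathbb R$. Then
$$\mathbb P\big(\operatorname{dist}(R\sin\Theta+a,2\pi\mathbb Z)\le\eta\big)\le C\sqrt\eta . \tag{3.2}$$
Indeed, the event $|\cos\Theta|\le\sqrt\eta$ has probability at most $C\sqrt\eta$. Outside it, $\sin\Theta$ has density at most $C/\sqrt\eta$, and it must lie in a set of measure at most $C\eta$.

*Step 2: Resampling the early noise.* Let $\Omega_n$ be the event that (3.1) holds from index $n$ on, so $\mathbb P(\Omega_n)\to1$. For $M>n$ let
$$\mathcal G_M=\mathcal F_0\vee\sigma(W_t-W_{t_M}:t\ge t_M).$$
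Take two copies of the solution that are conditionally independent given $\mathcal G_M$. Put
$$d_m=\operatorname{dist}\big((m-1)^5(x_m-x_m'),2\pi\mathbb Z\big).$$

The variable $\zeta_M$ of the first copy is independent of $(x_{M+1},x_M')$. By (3.1) and (3.2), $\mathbb P(\Omega_n,\ d_M\le M^{-4})\le CM^{-2}$.

For $n\le m<M$ the two copies share $\zeta_m$. The conditional law of $x_{m+1}$ given $\mathcal G_M$ is $\mathcal F_{t_{m+1}}$-measurable, so $\zeta_m$ is independent of $(x_{m+1},x_{m+1}')$. On $\Omega_n\cap\Omega_n'$, up to an error $2m^{-10}$,
$$x_m-x_m'=-2\sin\tfrac{m^5(x_{m+1}-x'_{m+1})}2\,\sin\Big(m^5\zeta_m+\tfrac{m^5(x_{m+1}+x'_{m+1})}2\Big).$$
If $d_{m+1}>(m+1)^{-4}$ and $m$ is large, the factor in front of the second sine has modulus at least $(m-1)^{-5}$. Hence (3.2) gives
$$\mathbb P\big(\Omega_n\cap\Omega_n',\ d_{m+1}>(m+1)^{-4},\ d_m\le m^{-4}\big)\le Cm^{-2}.$$
Summing over $m$, we find, uniformly in $M$,
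$$\mathbb P(|x_n-x_n'|<n^{-9})\le2\mathbb P(\Omega_n^c)+C/n. \tag{3.3}$$

*Step 3: The limit $M\to\infty$.* The fields $\mathcal G_M$ increase to $\mathcal F_0\vee\sigma(W)$, so the conditional laws of $x_n$ converge weakly almost surely. The event in (3.3) is open. Hence (3.3) also holds for copies that are conditionally independent given $\mathcal F_0\vee\sigma(W)$.

If these copies agree in $L^2(0,t;L^2_\sigma)$, then $x_n=x_n'$ for all large $n$, by weak continuity. By (3.3) this has probability zero, which is the assertion. ∎

## 4 Shear packets

### 4.1 The linearization at a Kolmogorov flow

For large $A$ let $K=Ae^{-t}\cos(x_2+\theta)e_1$ and $\tau(t)=A(1-e^{-t})$. The equation
$$(\partial_t-\Delta)w+2\mathcal D(K\odot w)=0 \tag{4.1}$$
acts separately on each *fibre* $\{\xi_n=p+ne_2:n\in\mathbb Z\}$, $p\in\mathbb R^3$. On a fibre, $\|\cdot\|$ is the $\ell^2$ norm. Changing $\theta$ is a translation, so we compute with $\theta=0$. We have the energy estimate and the Orr–Sommerfeld equation
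$$\tfrac{\mathrm d}{\mathrm dt}\|w\|\le Ae^{-t}\|w_2\|,\qquad(\partial_t-\Delta)\Delta w_2+K_1\partial_1(\Delta+1)w_2=0. \tag{4.2}$$
For $p_1\ne0$ put $d_n=1-|\xi_n|^{-2}$ and $f_n=|d_n|^{1/2}\widehat{\Delta w_2}(\xi_n)$. Then
$$\partial_\tau f=\mathcal M_pf-\nu|\xi|^2f,\qquad\nu=e^t/A,\qquad\mathcal M_p=-ip_1B\mathsf J. \tag{4.3}$$
The only non-zero entries of $B$ are $B_{n,n+1}=B_{n+1,n}=\frac12|d_nd_{n+1}|^{1/2}$. Further, $\mathsf J=P_+-P_-$, where $P_-=1-P_+$ projects onto the at most two indices with $d_n<0$. Thus $\mathcal M_p$ is skew-adjoint up to finite rank.

Let $\gamma(p)=|p_1|\,\|P_+BP_-\|$, with $\gamma=0$ if $p_1=0$. Let $\lambda$ be the supremum over $p$ of the real parts of the spectrum of $\mathcal M_p$.

**Lemma 4.1.** *i) $\operatorname{Re}\langle\mathcal M_pf,f\rangle\le\gamma(p)\|f\|^2$, and $\gamma(p)\le2\min(1,|p_1|^{1/2})$.*

*ii) If $\gamma(p)>1/4$, the fibre has exactly one point in the unit ball, which we take as $p$. Then $2|p_2|<|p|^2$, and $|\xi|^2-1+\xi_1^2/|\xi|^2\ge c>0$ on the fibre.*

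*iii) $\lambda>1/4$, and $\lambda$ is attained at a point $p_0=(k,\beta,0)$ with $k>0$.*

*Proof.* We have $\operatorname{Re}\langle\mathcal M_pf,f\rangle=2\operatorname{Re}\,ip_1\langle BP_-f,P_+f\rangle$ and
$$4\gamma^2=\max_{d_n<0}\ p_1^2|d_n|\big((d_{n-1})_++(d_{n+1})_+\big).$$
Since $(d_{n\pm1})_+\le3|\xi_n|$ when $d_n<0$, this gives i).

For ii), let $\xi,\xi'$ be neighbours with $|\xi|<1<|\xi'|$. Put $m=p_1^2+p_3^2$ and $a=\xi\cdot\xi'$. Then $|\xi|^2|\xi'|^2=a^2+m$ and $|\xi|^2+|\xi'|^2=2a+1$, whence
$$|\xi|^2|\xi'|^2-4m(1-|\xi|^2)(|\xi'|^2-1)=(a-2m)^2+m(1-2a)^2\ge0 .$$
So a single neighbour contributes at most $1/4$ to $4\gamma^2$. If $\gamma>1/4$, both neighbours of the maximizing point $p$ lie outside the closed unit ball. This means $2|p_2|<y:=|p|^2$.

By concavity, $d_1+d_{-1}\le2y/(1+y)$. Therefore $p_1^2>\frac{1+y}{8(1-y)}$, and in particular $p_1^2>1/8$ and $y<7/9$. The last inequality of ii) follows at once for $|\xi|\ge1$. At $\xi=p$ it follows from $1+y-8y(1-y)^2>0$ on $[0,1]$. For $y\le1/3$, write this polynomial as $(1-4y)^2+y(1-8y^2)$. For $y\ge1/3$, use $8y(1-y)^2\le32/27$.

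For iii), take $p=(3^{-1/2},0,0)$, so that $d_0=-2$ and $d_{\pm1}=1/4$. Let $\mathcal M_+=P_+\mathcal M_pP_+$, and let $\mathsf e$ be the unit vector with equal entries at $n=\pm1$. The spectral measure $\varrho$ of $i\mathcal M_+$ at $\mathsf e$ is even, with second moment $d_2/48<1/48$. Eliminating $P_+f$, we see that $z>0$ is an eigenvalue if
$$\frac1{12}\int\frac{\mathrm d\varrho(x)}{z^2+x^2}=1 .$$
By Jensen's inequality the left side exceeds $1$ at $z=1/4$. It tends to zero at infinity, so $\lambda>1/4$.

For $\lambda'>1/4$ the set $\{\gamma\ge\lambda'\}$ is compact by ii), and $\mathcal M_p$ is norm continuous on it. So the supremum is attained. Finally $\mathcal M_p=(p_1/\sqrt m)\mathcal M_{(\sqrt m,p_2,0)}$, which is Squire's transformation. As the spectrum is even, a maximizer has $p_3=0$, and we may take $p_1>0$. ∎

Fix a small $\varepsilon>0$ and set
$$G=e^{\lambda A},\quad L=G^\varepsilon,\quad\delta=L^{-10},\quad b=L^{-1/16},\quad t_-=L^{-2},\quad T=A^2,\quad t_+=L^3 .$$
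We work at an integer scale $N\ge G^{1/50}$. In this section, $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le G^{o(1)}Y$ as $A\to\infty$, uniformly in all parameters other than $\varepsilon$. Define
$$\mathcal IF=\int_0^te^{(t-s)\Delta}F\,\mathrm ds,\qquad\mathcal T_V\Sigma=2\mathcal I(V\odot\mathcal D\Sigma),\qquad\mathcal B(\Sigma,\Sigma')=\mathcal I(\mathcal D\Sigma\odot\mathcal D\Sigma').$$
Put $\mathcal T=\mathcal T_K$, $R_a=(1+a\mathcal T)^{-1}$ and $R=R_1$.

**Lemma 4.2 (Sharp growth).** *Let $0\le a\le1$ and $\min(\gamma(p),\lambda)\le m\le\lambda$. On the fibre of $p$, the operator $R_a$ has norm $\lesssim1$ with respect to $\sup_{t\le T}e^{-m\tau(t)}\|\Sigma(t)\|_{t+t_-}$.*

*Proof.* Each application of $\mathcal T$ gains a factor $CA\langle\xi\rangle^{-1}$, and
$$R_a=\sum_{i<22}(-a\mathcal T)^i+(a\mathcal T)^{11}R_a(a\mathcal T)^{11}.$$
So it suffices to consider (4.1) with $aK$ in place of $K$, zero datum, and a solenoidal force bounded by $\langle\xi\rangle^{-8}e^{m\tau}$, and to prove $\|w\|\lesssim e^{m\tau}$. By (4.2) it is enough to bound $w_2$.

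Suppose $|p_1|\le A^{-2}$. Let $X$ and $X'$ be the norms of $w_2$ on $|\xi|\ge1/2$ and on $|\xi|<1/2$. The coupling coefficient in (4.2) is at most $Ae^{-t}|p_1|(1+2/|\xi|)$. Up to the force, this gives
$$\dot X\le CAe^{-t}|p_1|(X+X'),\qquad\dot X'\le CAe^{-t}X .$$
Gronwall's lemma for $AX+X'$ gives the bound.

Suppose $|p_1|\ge A^{-2}$. Then (4.2) recovers $w_2$ from $f$ with a loss $A^C$. If $\gamma(p)\le\lambda$, Lemma 4.1 i) bounds $f$.

It remains to treat the compact set $\{\gamma\ge\lambda\}$. Given $\eta>0$, choose $\tau_0$ such that $2+\|e^{\tau_0\mathcal M_p}\|^2\le e^{2(\lambda+\eta)\tau_0}$ on this set. We claim that, for small $\nu_0$, the propagator of (4.3) has norm at most $e^{(\lambda+\eta)\tau_0}$ over any interval of length $\tau_0$ on which $\nu\le\nu_0$.

Indeed, take solutions $f^j$ with unit data, $\sup\nu_j\to0$ and $p_j\to p$. A subsequence converges coordinatewise to a solution $f$ with $\nu=0$. The form $\operatorname{Re}\langle\mathcal M_pf,f\rangle$ involves only three coordinates, so
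$$\limsup_j\|f^j(\tau_0)\|^2\le1+\|f(\tau_0)\|^2-\|f(0)\|^2 .$$
This proves the claim. The region $\nu>\nu_0$ has length at most $1/\nu_0$ in the time variable $a\tau$. As $\eta$ is arbitrary, the lemma follows. ∎

The function $\mu(\xi)=\min(\lambda,2|\xi_1|^{1/2})$ is subadditive. Define
$$\|\Sigma\|_{\mathcal X}=\sup_{t\le T}\|e^{-\tau\mu(D)}\Sigma(t)\|_{t+t_-},\qquad\|\Sigma\|_{\mathcal Y}=\sup_{t\le T}\|e^{(A-\tau)\mu(D)}\Sigma(t)\|_{t+t_-}.$$
On both spaces, $\mathcal T$ and $R_a$ have norm $\lesssim1$. From (2.3), subadditivity, and $L^3e^{\lambda\tau(1)}\le G$ we get
$$\|\Sigma\|_{\mathcal Y}\le G\|\Sigma\|_{\mathcal X},\qquad\|\mathcal B(\Sigma,\Sigma')\|_{\mathcal Y}\lesssim\min\big(L^3\|\Sigma\|_{\mathcal Y}\|\Sigma'\|_{\mathcal Y},\ G^2\|\Sigma\|_{\mathcal X}\|\Sigma'\|_{\mathcal X}\big). \tag{4.4}$$
The symbols of $\mathcal D$ and of the heat semigroup are Lipschitz. This gives the following commutation rule.

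**(C)** For $|h|\le A^{-2}$, multiplication by $e^{ih\cdot x}$ is bounded on $\mathcal X$ and $\mathcal Y$, and commutes with $\mathcal T$ and $R_a$ up to $O(|h|)$. It can be moved from either argument of $\mathcal B:\mathcal X\times\mathcal X\to\mathcal Y$ to the value, up to $O(|h|G^2)$.

In any of our norms, we measure localization near $x=0$ by $\operatorname{osc}\Sigma=\sup_{|h|\le1/L}\|(e^{ih\cdot x}-1)\Sigma\|$.

### 4.2 The quadratic response

For a potential $\Sigma_0$ let $F_{\Sigma_0}=\mathbf 1_{t\ge t_-}e^{(t-t_-)\Delta}\Sigma_0$. Then $v=\mathcal DRF_{\Sigma_0}$ solves (4.1) with $v(t_-)=\mathcal D\Sigma_0$. Define the symmetric matrix
$$Q(\Sigma_0)=-\int_{t_-}^T\!\!\int\big[v\otimes v+(\partial_2K_1)\,v_2\ e_1\odot(v-v_2e_2)\big]\,\mathrm dx\,\mathrm dt, \tag{4.5}$$
and let $Q(\cdot,\cdot)$ be its polarization. By Plancherel, $Q$ is an integral over the fibres of Hermitian forms $q_p$, and
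$$|q_p|\le CA\int\|v\|^2\mathrm dt,\qquad|Q(\Sigma_0)|\lesssim G^2\|\Sigma_0\|_{t_-}^2 .$$
The energy identity for (4.1) gives
$$(q_p)_{11}-(q_p)_{22}=\int_{t_-}^T\big(\|\nabla v\|^2-\|v_1\|^2+\|v_2\|^2\big)\mathrm dt+\tfrac12\|v\|^2\Big|_{t_-}^T .$$
Incompressibility implies $|\hat v_1|^2\le(1-\xi_1^2/|\xi|^2)|\hat v|^2$. Hence, by Lemma 4.1 ii),
$$(q_p)_{11}-(q_p)_{22}\ge c\int\|v\|^2\mathrm dt-\tfrac12\|v(t_-)\|^2\qquad\text{if }\gamma(p)>\tfrac14. \tag{4.6}$$

**Lemma 4.3 (The most unstable fibre).** *For large $A$ there are trace-free complex matrices $\ell_n$ with $|\ell_n|\le Ce^{-c|n|}$ and $|\ell_0|\ge c$, such that*
$$\max_n|\ell_n:S|\ge c|S_{11}-S_{22}|\qquad\text{for symmetric }S,$$
*and such that on the fibre of $p_0$*
$$v=\ell^\theta(\Sigma_0)\,v^*+O(L^4\|\Sigma_0\|_{t_-})\ \text{ in }L^\infty_t\ell^2,\qquad\ell^\theta(\Sigma_0)=\sum_ne^{-in\theta}\ell_n:\hat\Sigma_0(\xi_n).$$
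*Here $v^*$ is the response to a bounded input $\Phi^*$ on the mode $n=0$ with $\ell_0:\Phi^*=1$. It satisfies $\int\|v^*\|^2\mathrm dt=G^{2+o(1)}$.*

*Proof.* Take $\theta=0$, and write $\mathcal M=\mathcal M_{p_0}$ and $(f,g)=\langle\mathsf Jf,g\rangle$. This form has one negative direction, and both $\mathcal M$ and $\mathcal M^*$ are skew for it.

*Step 1: Eigenvectors.* Let $\psi$ be an eigenvector of $\mathcal M^*$ whose eigenvalue has real part $\lambda$. Then $\psi'=((-1)^n\psi_n)$ has the opposite eigenvalue. By skewness $(\psi,\psi)=(\psi',\psi')=0$, so $(\psi,\psi')=-2\sum_{n\text{ odd}}|\psi_n|^2<0$. Skewness now forces the eigenvalue to equal $\lambda$. Since $(\psi,\psi)=0$, we have $\psi_0\ne0$. The eigenvalue equation then gives $\psi_1\ne0$ or $\psi_{-1}\ne0$.

For $\omega_n=e^{c\min(|n|,n_0)}$ with $c$ small we have, uniformly in $n_0$,
$$\operatorname{Re}\langle\omega^2\mathcal M^*g,g\rangle\le\tfrac\lambda4\|\omega g\|^2+C\|g\|^2. \tag{4.7}$$
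In particular, $\psi$ decays exponentially.

*Step 2: The adjoint solution.* Fix a small $\nu_0$ and define $t_*$ by $\nu(t_*)=\nu_0$. Let $g$ solve the adjoint of (4.3) on $[t_-,t_*]$ with $g(t_*)=\psi$. In reversed time, $\dot g=\mathcal M^*g-\nu|\xi|^2g$. The derivative of $(g,g)$ is at most $-2\nu(g,g)$, so $(g,g)\le0$.

Write $g=a\psi+a'\psi'+g^\perp$, with $g^\perp$ orthogonal to $\psi,\psi'$ for $(\cdot,\cdot)$. The form is uniformly positive on this complement, because $\psi+\psi'$ is a negative vector. Hence $\|g^\perp\|^2\le C|a||a'|$. Testing the equation with $\psi'$ and $\psi$ gives
$$|\dot a-\lambda a|+|\dot a'+\lambda a'|\le C\nu(|a|+|a'|).$$
Thus $|a'|\le|a|$ throughout, and $|a|$ grows at a rate of at least $\lambda/2$. At $t_-$ we get $|a|=G^{1+o(1)}$ and $a'/a\to0$ as $A\to\infty$. By (4.7), $\|\omega g\|\le C|a|$. So $g_A=g(t_-)/a(t_-)$ converges to $\psi$, with uniform exponential decay. Define $\ell_n$ by
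$$\sum_n\ell_n:\hat\Sigma_0(\xi_n)=\langle f(t_-),g_A\rangle .$$

For symmetric $S$ and $\xi=(k,m,0)$, the second component of $\mathcal P(\xi)S\xi$ is
$$k|\xi|^{-2}\big[km(S_{22}-S_{11})+(k^2-m^2)S_{12}\big].$$
For $m=\beta$ and $m=\beta\pm1$, the two linear forms in brackets have determinant of modulus $k(|p_0|^2\pm\beta)>0$. This proves the lower bounds for $\ell_n$.

*Step 3: The dichotomy.* The pairing $\langle f,g\rangle$ is constant in time. For the input $\Phi^*$ it gives $\|v^*(t_*)\|\ge G^{1-o(1)}$. With (4.2) and Lemma 4.2, this determines $\int\|v^*\|^2$.

If the pairing vanishes, then $(g,g)\le0$ forces $(f,f)\ge0$ on $[t_-,t_*]$. Moreover
$$\tfrac{\mathrm d}{\mathrm dt}(f,f)+2(f,f)=-2\sum_n\big||\xi_n|^2-1\big||f_n|^2 ,$$
so $\int_{t_-}^{t_*}\|f\|^2\le C\|f(t_-)\|^2\le CL^7\|\Sigma_0\|^2_{t_-}$. After $t_*$ only a bounded $\tau$-interval remains. Lemma 4.1 i) and (4.2) give $v=O(L^4\|\Sigma_0\|_{t_-})$. ∎

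**Proposition 4.4 (Squaring and projection).** *Let $S\neq0$ be real symmetric with $|S|\le A^2|S_{11}-S_{22}|$. There is a phase $\theta$ for which the following hold.*

*i) $Q=Q(S\mathsf h_{t_-})$ satisfies $|Q|=G^{2+o(1)}|S|^2$ and $|Q|\le CA(Q_{11}-Q_{22})$.*

*ii) There are a real potential $\phi$, a real linear functional $\ell$ and a real symmetric matrix $S^*$ such that, for all real potentials $Z$,*
$$2Q(\phi,Z)=b^3\big(\ell(Z)S^*+O(bG^2\|Z\|_{t_-})\big),\qquad|\ell(Z)|\le C\|Z\|_{t_-}.$$
*They have these properties:*

- *$\phi$ has spectrum in $|\xi|\le1$, $\|\phi\|_{t_-}\le C$ and $\operatorname{osc}\phi\le L^{-1/2}$.*
- *$S^*$ depends only on $A$, with $|S^*|=G^{2+o(1)}$ and $|S^*|\le CA(S^*_{11}-S^*_{22})$.*
- *There is a trace-free symmetric $E$ with $|E|\le C$ and $E:S\ge c|S_{11}-S_{22}|$, such that $\ell(X\mathsf h_{t_-})=E:X+O(t_-|X|)$ for symmetric $X$.*

*Proof.* A Fourier series is somewhere at least as large as each of its coefficients. So we can choose $\theta,\theta'$ such that $e^{i\theta'}\sum_ne^{-in\theta}\ell_n:S\ge c|S_{11}-S_{22}|$.

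For i), Lemma 4.3 gives $\int\|v\|^2\ge G^{2-o(1)}|S|^2$ on the fibre of $p_0$. By (C) this persists for $p$ in a ball of radius $G^{-o(1)}$. By Lemma 4.2, the fibres with $\gamma\le1/4$ and the terms $\|v(t_-)\|^2$ contribute $O(L^5e^{A/2}|S|^2)$ in total. This is negligible, since $\lambda>1/4$ and $\varepsilon$ is small. Now (4.6) gives i).

For ii), let $S^*=q_{p_0}(\Phi^*,\Phi^*)$. It is independent of $\theta$ by translation invariance, and its bounds follow from (4.6). Take a cutoff $\varrho\ge0$ supported in $|p-p_0|\le b$, with $\varrho+b|\nabla\varrho|\le C$ and $4\int\varrho=b^3$. Let $\hat\phi=\varrho e^{-i\theta'}\Phi^*$ near $p_0$, extended by conjugate symmetry.

By (C), we may replace $q_p$ by $q_{p_0}$ on the support of $\varrho$, with error $O(bG^2)$. Lemma 4.3 then gives the formula with
$$\ell(Z)=4b^{-3}\operatorname{Re}\int\varrho(p)\,e^{i\theta'}\sum_ne^{-in\theta}\ell_n:\hat Z(p+ne_2)\,\mathrm dp .$$
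Take for $E$ the symmetric part of $\operatorname{Re}\,e^{i\theta'}\sum_ne^{-in\theta}\ell_n$. ∎

### 4.3 Localization and the nonlinear problem

Let $\chi$ be the squared modulus of the average of $e^{ih\cdot x}$ over the lattice points $|h|\le1/(2L)$. Then $0\le\chi\le1$, and $\chi$ is a convex combination of the $e^{ih\cdot x}$ with $|h|\le1/L$. By Bernstein's inequality,
$$\|\nabla^j\chi\|_{L^\infty}\le C_jL^{-j},\qquad\|\nabla^j\chi\|_{L^1}\le C_jL^{3-j}.$$

**Lemma 4.5 (The packet).** *There is a real solenoidal $V$ with $(\partial_t-\Delta)V+\mathcal D(V\otimes V)=\mathcal D\rho$ and*
$$|\hat V|\le CA^2L^3|\xi|e^{-t/2},\qquad|V-\chi K|_0\lesssim L^{-1/2}e^{-t/2},\qquad|\hat\rho|\le L^{-30}.$$
*The spectra of $V$ and $\rho$ lie in $|\xi|\le C$ and within $C/L$ of $\mathbb Ze_2$. Moreover, $\mathcal R=(1+\mathcal T_V)^{-1}$ has norm $\lesssim1$ on $\mathcal X$ and on $\mathcal Y$.*

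*Proof.* *Step 1: Construction.* Let $V^1=e^{t\Delta}\mathcal P(\chi K(0))$. For $m\ge2$ solve
$$(\partial_t-\Delta)V^m=-\mathcal P\sum_{i+j=m}V^i\cdot\nabla V^j,$$
forward from $t=0$ on $|\xi|>1/2$ and backward from $t=\infty$ on $|\xi|\le1/2$. The spectrum of $V^m$ lies in $2m+1$ balls of radius $m/L$ around points of $\mathbb Ze_2$. We claim
$$|\hat V^m|\le C_mA^mL^{3-(m-1)/2}e^{-t/2},$$
with a further factor $L^{-1/2}$ on the central ball. The induction has three cases.

- Away from the central ball, incompressibility gives $|\hat V^i_2|\le C|\hat V^i|/L$. So advection by this part gains $1/L$.
- The central part advecting a non-central part gains $L^{-1/2}$, and the result is non-central.
- Two central parts gain $L^{-2}$.

Take $V=\sum_{m\le70}V^m$, and let $\rho$ be the sum of $V^i\otimes V^j$ over $i,j\le70<i+j$. The factor $|\xi|$ near the origin comes from $\mathcal D$.

*Step 2: The inverse.* We have $\mathcal T_V=\mathcal T\chi+O(L^{-1/2})$. Expand the operator-valued function $x\mapsto R_{\chi(x)}$ as $\sum_hR^he^{ih\cdot x}$. Every fixed derivative of $a\mapsto R_a$ has norm $\lesssim1$. Integration by parts and the bounds on $\chi$ thus give $\sum_h\langle Lh\rangle^j\|R^h\|\lesssim1$ for each fixed $j$.

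Multiplication by $e^{ih\cdot x}$ has norm at most $C\langle Lh\rangle^{5+2/\varepsilon}$. Hence $\tilde R=\sum_hR^h\circ e^{ih\cdot x}$ has norm $\lesssim1$, and $\tilde R+\mathcal T\tilde R\chi=1$. The same argument for $a\mapsto[\chi,R_a]$, together with (C), gives $[\chi,\tilde R]=O(1/L)$. Therefore $(1+\mathcal T_V)\tilde R=1+O(L^{-1/2})$. The Volterra operator $1+\mathcal T_V$ is injective, and the bound follows. ∎

**Proposition 4.6 (The gate).** *Let $S_c=O(\delta^2)$ be a real symmetric matrix. Put $\hat\phi_c=S_c\mathbf 1_{|\xi|\le1/L}$ and $g=V(0)+\mathcal D\phi_c$. Let $U$ be a regular solution on $[0,t_+]$ with*
$$\int\langle G^{1/50}\xi\rangle^{60}|\hat U(t)|\,\mathrm d\xi\le CG^{-1/50},\qquad\varsigma\le L^{-30}. \tag{4.8}$$
*Let $U'$ be the regular solution with datum $U(0)+g$. Suppose $\Sigma_0=\Phi+Z$, where, in the norm $\|\cdot\|_{t_-}$,*
$$\|\Phi\|\lesssim\delta/G,\qquad\operatorname{osc}\Phi\lesssim L^{-1/2}\delta/G,\qquad\|Z\|\lesssim L^{-1/4}\delta/G .$$
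*Then the regular solution starting at $t_-$ from $U'(t_-)+\mathcal D\Sigma_0$ exists up to $t_+$. There it equals $U(t_+)+\mathcal D\Sigma_+$, where*
$$\big\|\Sigma_+-\big(S_c+Q(\Sigma_0)\big)\mathsf h_{t_+}\big\|_{t_+}\lesssim L^{-1/2}\delta^2 .$$

*Proof.* *Step 1: Expansion.* We seek $U+V+\mathcal D\Sigma$ on $[0,T]$, equal to $U'$ before $t_-$ and to the required solution afterwards. The equation for $\Sigma$ is
$$\Sigma+\mathcal T_V\Sigma+\mathcal B(\Sigma,\Sigma)=F_{\Sigma_0}+e^{t\Delta}\phi_c+\mathrm{Err}(\Sigma).$$
Here Err collects $\mathcal I\rho$ and all terms containing $U$, $\mathcal E$ or $\mathcal N$.

The weight $e^{A\mu}$ is bounded on the spectra of $V$ and $\rho$. Everywhere, it is at most $C\langle G^{1/50}\xi\rangle^{51}$. By (4.8) and $N\ge G^{1/50}$, the map Err is therefore $O(L^{-27})$ on the unit ball of $\mathcal Y$, and so is its Lipschitz constant. Also $\mathcal Re^{t\Delta}\phi_c=e^{t\Delta}\phi_c+O(\delta^2/L)$, because $\mathcal D\phi_c=O(\delta^2/L)$.

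By (4.4) and the contraction principle, there is a solution of size $O(\delta)$ in $\mathcal Y$. With $\Sigma_1=\mathcal RF_{\Sigma_0}$, it satisfies
$$\Sigma=\Sigma_1-\mathcal R\mathcal B(\Sigma_1,\Sigma_1)+e^{t\Delta}\phi_c+O(\delta^2/L)\qquad\text{in }\mathcal Y .$$

*Step 2: The linear term is negligible at time $T$.* We have $\|\Sigma_1\|_{\mathcal X}\lesssim\delta/G$. Where $\mu\le\lambda/2$, this bounds $\Sigma_1(T)$ by $O(\delta G^{-1/2})$. Elsewhere $|\xi|\ge c$. There the identity $\Sigma_1=F_{\Sigma_0}-\mathcal T_V\Sigma_1$ and the decay of $V$ give the bound $e^{-cA^2}$. Likewise, $V(T)$ has a potential of size $e^{-cA^2}$, which we add to $\Sigma(T)$.

*Step 3: Removing the cutoff.* The resolvent identity and (C) give
$$\mathcal R-R=\mathcal R\mathcal TR(1-\chi)+O(L^{-1/2})=(1-\chi)R\mathcal T\mathcal R+O(L^{-1/2}).$$
Note that $\|(1-\chi)F\|\le\operatorname{osc}F$. The first formula allows us to replace $\mathcal RF_\Phi$ by $RF_\Phi$. In the cross term, the second formula allows us to replace $\mathcal RF_Z$ by $RF_Z$, since by (C) the factor $1-\chi$ can be moved onto $RF_\Phi$. The term quadratic in $Z$ is $O(L^{-1/2}\delta^2)$. Thus
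$$\mathcal B(\Sigma_1,\Sigma_1)=B^*+O(L^{-1/2}\delta^2),\qquad B^*=\mathcal B(RF_\Phi,RF_\Phi+2RF_Z).$$
By (C), both $\operatorname{osc}B^*$ and $\operatorname{osc}RB^*$ are $O(L^{-1/2}\delta^2)$. Up to this error, $\mathcal RB^*=RB^*$, and $\widehat{RB^*}(T,\xi)=\widehat{RB^*}(T,0)$ for $|\xi|\le1/L$.

*Step 4: The zero mode.* Restoring the term quadratic in $Z$, we have to evaluate $\hat\Sigma^*(T,0)$, where
$$(\partial_t-\Delta)\Sigma^*+2K\odot w=-v\otimes v,\qquad w=\mathcal D\Sigma^*,\qquad\Sigma^*(0)=0 .$$
The average of $w_2$ over $(x_1,x_3)$ vanishes. Hence $m_i=\int K_1w_i\,\mathrm dx$ satisfies $m_2=0$ and
$$\dot m_i=-2m_i+\int(\partial_2K_1)\,v_iv_2\,\mathrm dx,\qquad i=1,3.$$
Inserting this into $\hat\Sigma^*(T,0)=-\iint v\otimes v-2e_1\odot\int m\,\mathrm dt$ gives (4.5), up to $e^{-cA^2}$.

We have shown that $\|\Sigma(T)\|_T\lesssim\delta^2$, and that $\hat\Sigma(T,\xi)=S_c+Q(\Sigma_0)+O(L^{-1/2}\delta^2)$ for $|\xi|\le1/L$. Now apply Lemma 2.5 on $[T,t_+]$, where $\vartheta\lesssim\delta^2$. The heat flow damps the frequencies $|\xi|>1/L$ by $e^{-L/2}$, and the assertion follows. ∎

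## 5 Detecting the noise

The gates are insensitive to smooth noise, so a separate packet is needed to read it. Set $(i,\kappa)=(2,1)$ if $\sigma^2\ne0$, and $(i,\kappa)=(1,3)$ otherwise. By Korn's inequality and a translation, we may assume that some field in the range of $\sigma^i$ has a gradient $\Gamma_0$ at $x=0$ with non-zero symmetric part. At scale $N$ put
$$\Gamma(t)=N^{1-\kappa}\,\nabla(\sigma^iW^i)(0,t/N^2).$$
Then $N^\kappa\Gamma$ is a Brownian motion of trace-free matrices, whose law does not depend on $N$. In this section $T=\log^2N$. The notation $O(\cdot)$ allows factors $N^{o(1)}$, which may depend on the path.

**Proposition 5.1 (The detector).** *Let $E$ be symmetric and trace-free with $|E|=1$, and let $N^{-1/100}\le\alpha\le N^{-c}$. At scale $N$, let $U_0$ be deterministic, with spectrum in $|\xi|\le N^{-2/3}$ and $|U_0|_0\le N^{-2/3}$.*

*For large $N$ there is a deterministic solenoidal $g$, with spectrum in $|\xi|\le3$ and $|\hat g|\le C\alpha|\xi|$, such that the regular solutions $U,U'$ with data $U_0$, $U_0+g$ satisfy*
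$$U'(T)-U(T)=\alpha^2N^{-\kappa}\mathcal D\Sigma,\qquad\|\Sigma\|_T=O(1),\qquad\hat\Sigma(\xi)=X+O(\alpha)\quad\text{for }|\xi|\le\alpha .$$
*The random symmetric matrix $X$ satisfies*
$$E:X=\int_0^Tk(s)\beta(s)\,\mathrm ds+O(\alpha).$$
*Here $k>0$ is a fixed, exponentially decaying function, and $\beta$ is a linear functional of $N^\kappa\Gamma$. It is a real Brownian motion with variance parameter in $[c,C]$, and it does not depend on $\alpha$ or $U_0$.*

*Proof.* *Step 1: The profile.* For $\omega\in S^2$ and $e\perp\omega$ define
$$q_\Gamma(\omega,e)=\begin{cases}Ee\cdot\Gamma e-2(\omega\cdot Ee)(\omega\cdot\Gamma e)-(\omega\cdot\Gamma\omega)(e\cdot Ee),&\kappa=3,\\2(\omega\cdot Ee)(\omega\cdot\Gamma e)+2(\omega\cdot\Gamma\omega)(e\cdot Ee),&\kappa=1.\end{cases}$$
Sum $q_{\Gamma_0}$ over an orthonormal basis of $\omega^\perp$. The result is a quadratic form in $\omega$ plus $3$, respectively $-4$, times $(\omega\cdot E\omega)(\omega\cdot\Gamma_0\omega)$. This product does not agree with a quadratic form on $S^2$, because the irreducible polynomial $|\omega|^2$ divides neither factor. Hence $q_{\Gamma_0}$ is not a linear function of $e\otimes e$. So the vectors $(e\otimes e,q_{\Gamma_0}(\omega,e))$ span $\mathbb R^{3\times3}_{\rm sym}\times\mathbb R$.

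Their average over all orthonormal pairs is an interior point of the convex cone they generate, and has first component $I/3$. Thus some $(I,a)$ with $a\ne0$ is interior to the cone generated by finitely many of them. Perturb the directions $\pm\omega$ to be distinct, and replace each vector by a narrow bump. This produces a smooth, even, tangent field $e(\omega)$ with
$$\int_{S^2}e\otimes e=I,\qquad\mathfrak q(\Gamma_0)\ne0,\qquad\text{where }\mathfrak q(\Gamma)=\int_{S^2}q_\Gamma(\omega,e(\omega))\,\mathrm d\omega .$$
By compactness in $E$, finitely many such fields suffice to ensure $|\mathfrak q(\Gamma_0)|\ge c$.

Fix a real $0\ne\varrho\in C_c^\infty(2,3)$ and let $\hat V_1=e^{-t|\xi|^2}\varrho(|\xi|)e(\xi/|\xi|)$. Then, for a scalar function $r$,
$$\widehat{V_1\otimes V_1}(t,\xi)=r(t)I+O\big((|\xi|+N^{-1})e^{-4t}\big). \tag{5.1}$$

*Step 2: A packet that disappears in the absence of noise.* Let $\bar U$ be the noiseless solution with datum $U_0$. Let $\varphi$ be an even cutoff, equal to $1$ for $|\xi|^2\le1$ and to $0$ for $|\xi|^2\ge1+1/T$, with Lipschitz constant $CT$. Put
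$$\mathcal GF=(1-\varphi(D))\int_0^te^{(t-s)\Delta}F\,\mathrm ds-\varphi(D)\int_t^Te^{(t-s)\Delta}F\,\mathrm ds .$$
Let $\|F\|_{\mathcal Z}$ be the supremum over $t\le T$ of $e^t$ times the Lipschitz norm (including the supremum norm) of $\langle\xi\rangle^5\hat F(t)$. Products are bounded in $\mathcal Z$. The operator $\mathcal D\mathcal G$ has norm at most $T^C$, and multiplication by $\bar U$ has norm $O(N^{-2/3})$. Hence
$$V=\alpha V_1-\mathcal D\mathcal G(V\otimes V+2\bar U\odot V)$$
has a solution $V=\alpha V_1+\alpha^2V_2+O(\alpha^3)$ in $\mathcal Z$, where $V_2=-\mathcal D\mathcal G(V_1\otimes V_1)$.

The field $\bar U+V$ solves the noiseless equation, and $V(T)$ has a potential of size $e^{-T/2}$. We take $g=V(0)$. Since $\mathcal D$ annihilates multiples of $I$, (5.1) shows that $\hat V_2$ has Lipschitz constant $O(\alpha)$ on $|\xi|\le2\alpha$.

*Step 3: The source created by the noise.* We have $U'=U+\tilde V+\mathcal D\tilde\Sigma$, with $\tilde V$ a translate of $V$ specified below. Here $\tilde\Sigma(0)=0$, and $\tilde\Sigma$ solves (2.6) around $U+\tilde V$ with an additional source. We claim that, in the norm $[\,\cdot\,]_T$, this source equals
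$$\alpha F_1+\alpha^2(F_2+F_3)+O(\alpha^3N^{-\kappa}),\qquad F_j=O(N^{-\kappa}).$$

Let $\kappa=3$. Put $z_0=z(0,t)$, and let the tilde denote translation by $\int_0^tz_0$. By Galilean invariance the source is $-2(U-\tilde{\bar U}-z_0)\odot\tilde V$. Here $z=O(N^{-2})$, and by Lemma 2.4 the first factor equals $z-z_0+O(N^{-10/3})$. In Fourier variables, multiplication by $z-z_0$ is a sum of differences with steps $h/N$. It therefore has size $O(N^{-3})$ on $\mathcal Z$. This gives the claim with
$$F_1=-2\Gamma x\odot V_1,\qquad F_2=0,\qquad F_3=-2(z-z_0)\odot V_2 ,$$
where $x$ stands for $i\nabla_\xi$ acting on the smooth function $\hat V_1$.

Let $\kappa=1$. Take $\tilde V=V$. Lemma 2.4 gives $U-\bar U=O(N^{-2})$, and Lemma 2.3 ii) gives the claim with
$$\begin{gathered}F_1=\nabla V_1(\Gamma+\Gamma^T),\qquad F_2=2V_1\odot\mathcal P^\perp\Gamma V_1,\\ F_3=\nabla V_2(\tilde\Gamma+\tilde\Gamma^T)+(\pi I-V_1\otimes V_1)\tilde\Gamma^T .\end{gathered}$$
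Here $\pi$ is associated with $V_1$ and normalized by $\hat\pi(t,0)=r(t)$.

In both cases $F_1$ has spectrum in $2\le|\xi|\le3$. By (5.1) and Step 2, $\hat F_3=O(\alpha N^{-\kappa})$ on $|\xi|\le\alpha$.

*Step 4: The response.* Let $w_1=\mathcal D\mathcal IF_1$. By (2.3), in the norms $\|\cdot\|_{t+1}$,
$$\tilde\Sigma=\alpha\mathcal IF_1+\alpha^2\mathcal I(F_2+F_3-2V_1\odot w_1)+O(\alpha^3N^{-\kappa}).$$
At time $T$, the first term and $\tilde V$ are negligible. This proves the assertions on $\Sigma$, with
$$X=N^\kappa\int_0^T\!\!\int(F_2-2V_1\odot w_1)\,\mathrm dx\,\mathrm dt .$$
Integrating the heat kernel in time gives, up to $O(e^{-T})$,
$$N^{-\kappa}E:X=\int_0^T\Big(\int E:F_2\,\mathrm dx-\big\langle\mathcal DF_1,(-\Delta)^{-1}EV_1\big\rangle\Big)\mathrm ds .$$
For $\kappa=1$ we have $\widehat{\mathcal DF_1}=-2(\xi\cdot\Gamma\xi)\hat V_1$. For $\kappa=3$ we have
$$\widehat{\mathcal DF_1}=(\Gamma^T\xi)\cdot\nabla_\xi\hat V_1-(I-2\omega\otimes\omega)\Gamma\hat V_1,\qquad\omega=\xi/|\xi| .$$
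Replace the lattice sum by an integral, and for $\kappa=3$ integrate by parts in $\xi$. In both cases the integrand in $s$ becomes
$$(2\pi)^{-3}\int_{\mathbb R^3}|\xi|^{1-\kappa}q_{\Gamma(s)}(\omega,\hat V_1)\,\mathrm d\xi=k(s)\,\mathfrak q(\Gamma(s)),$$
where $k(s)=(2\pi)^{-3}\int y^{3-\kappa}\varrho(y)^2e^{-2sy^2}\mathrm dy$. Take $\beta=\mathfrak q(N^\kappa\Gamma)$. ∎

## 6 Construction of the initial datum

*Proof of Theorem 3.4.* Fix $\varepsilon$ small, with $100\varepsilon<1/2-s$. The datum consists of $\bar u_0$ and of *cycles* $n\ge n_0$, where larger $n$ means finer scales. From fine to coarse, cycle $n$ has the following *layers*: a detector, a projecting gate $0$, and squaring gates $1,\dots,J$. From now on $O(\cdot)$ has its usual meaning. We omit the index $n$ where possible.

*Step 1: The squaring gates.* Put
$$a=\frac{1-290\varepsilon}{14}-\frac{7\varepsilon}{16},\qquad r=\frac{8/7+41\varepsilon/4}{1/7-a}=16+O(\varepsilon).$$
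In cycle $n$ let $A_j=15^{-j}r^n$, with the associated $G_j,L_j,\delta_j$, and let $b=L_0^{-1/16}$. Let $J$ be the largest index with $A_J\ge\sqrt n$. Then $e^{cn}\le2^J\le A_0$, and $\log L_J$ is comparable to $\sqrt n$. Set
$$N_0=\lceil G_0^{1/21}\rceil,\qquad S_0=b^7\delta_0^2\,S^*/|S^*|,$$
with $S^*$ from Proposition 4.4 for $A=A_0$.

Given $N_{j-1}$ and $S_{j-1}$, choose an integer $N_j$ such that $S_j^{\rm in}=(N_j/N_{j-1})^3S_{j-1}$ has norm between $\delta_j/G_j$ and $2\delta_j/G_j$. Take the phase given by Proposition 4.4 for $S_j^{\rm in}$, and set
$$S_j=\tfrac12Q(S_j^{\rm in}\mathsf h_{t_-}),\qquad S_c=-S_j .$$
Then $|S_j|=\delta_j^2G_j^{o(1)}$ and $|S_j|\le CA_j|(S_j)_{11}-(S_j)_{22}|$, so the construction can be continued. We obtain
$$(N_{j-1}/N_j)^3=G_j^{1-290\varepsilon+o(1)},$$
with an extra factor $b^7$ for $j=1$. Since $\sum_{j=1}^JA_j=(1/14+o(1))A_0$, it follows that
$$N_j\ge G_0^{1/42},\qquad N_j/N_{j+1}\ge G_j^{1/46},\qquad N_J^{-3}|S_J|=G_0^{-1/7+a+o(1)}. \tag{6.1}$$
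These choices do not involve other cycles. Let $t_n=L_J^3N_J^{-2}$ be the exit time of gate $J$.

*Step 2: The projecting gate and the detector.* Let $S$ be the final matrix $S_J$ of cycle $n+1$, expressed at the scale $N_0$ of cycle $n$. By (6.1) and the choice of $r$,
$$|S|=b^4\delta_0G_0^{-1+o(1)},\qquad|S|\le C\sqrt n\,|S_{11}-S_{22}| .$$
In particular, the scale $N_*$ of the last gate of cycle $n+1$ is at least $N_0^8$.

Apply Proposition 4.4 ii) to $S$, which gives $\phi,\ell,E$. For gate $0$ define
$$\Phi=\frac{n^5\,2^{-J}\,|S_0|}{b^3\,(E:S)\,|S^*|}\,\phi,\qquad S_c=-Q(\Phi).$$
The scalar factor equals $\delta_0G_0^{-1+o(1)}$. The datum of this layer is $g+\mathcal D\Phi$, with $g$ from Proposition 4.6.

The detector is placed at scale $N_d=N_0^{24/(3+\kappa)}$, which is $N_0^4$ or $N_0^6$, with the matrix $E/|E|$. Its output point stress, expressed at scale $N_0$, has the matrix $\alpha^2N_0^{-21}X$. Choose $\alpha$ such that
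$$\frac{\alpha^2N_0^{-21}|E|}{E:S}\int_0^{\log^2N_d}k(s)\beta(s)\,\mathrm ds$$
has variance one. Then $\alpha=L_0^{-41/8+o(1)}$, which is allowed in Proposition 5.1.

Let $\zeta_n$ be the same expression with $W_t$ replaced by $W_t-W_{t\wedge t_{n+1}}$. Since $N_d^2t_{n+1}\le N_0^{-3}$, this changes it by $O(N_0^{-1})$, both in $L^2(\Omega)$ and almost surely. So $\zeta_n$ has the required properties. Almost surely, $|\zeta_n|\le n$ for large $n$.

*Step 3: The datum.* Add the data of the layers to $\bar u_0$, from coarse to fine. For each detector, $U_0$ is the sum of $\bar u_0$ and all coarser layers.

At its own scale, the datum of a gate has bounded spectrum and $L^2$ norm at most $L_j^2$. Its Fourier transform is at most $L_j^4|\xi|$, and its norm $|\cdot|_0$ is at most $CA_j$. At scale $1$, its $H^s$ norm is thus at most $CN_j^{100\varepsilon+s-1/2}$. A detector has $H^s$ norm at most $CN_d^{s-1/2}$. So the series converges in $H^s$, and its sum $u_0$ tends to $\bar u_0$ as $n_0\to\infty$.

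By (6.1), the sum of everything coarser than gate $j$ has spectral radius and norm $|\cdot|_0$ at most $N_jG_j^{-1/50}$ at scale $1$. For the detector the corresponding bound is $N_d^{1/3}$. Lemma 2.4 therefore gives (4.8), almost surely for large $n$, and the hypothesis of Proposition 5.1 holds.

Lemma 2.4 also applies to the solution $U'$ whose datum includes the layer itself. At the scale of a gate it gives $|U'(t)|_t\le CA_j$ for $t\le t_-$. At the scale of a detector it gives $|U'(t)|_t\le\alpha N_d^{o(1)}$ for $t\le\log^2N_d$. These bounds justify the applications of Lemma 2.5 below.

Let $U_n$ be the regular solution whose datum consists of $\bar u_0$ and the cycles with index less than $n$.

*Step 4: Passage through one cycle.* Let $u$ be a Leray–Hopf solution in the form (2.4). Fix a typical path and let $n$ be large. Suppose that $u$ is regular just before a time $t'$, which at scale $1$ is at most $N_d^{-2}$. Suppose also that, at scale $N_0$,
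$$u(t')=U_{n+1}(t')+\mathcal D\Sigma,\qquad\|\Sigma\|_{t'}\le e^{C\sqrt n}|S|,\qquad(t')^{-3/2}\|\Sigma\|_{t'}\le e^{-c\sqrt n}. \tag{6.2}$$

Transfer $\Sigma$ by Lemma 2.5 to the final time of the detector. Add the detector's output, and transfer the sum to the time $t_-$ of gate $0$. Lemma 2.5, with the clock shifted by $t_-$, also shows that the potential $\Phi$ changes on $[0,t_-]$ only by the relative amount $CA_0/L_0$. So Proposition 4.6 applies with $\Sigma_0=\Phi+Z$, where, in $\|\cdot\|_{t_-}$,
$$Z=e^{(t_--t')\Delta}\Sigma+\alpha^2N_0^{-21}X\mathsf h_{t_-}+O\big(e^{-c\sqrt n}(\|\Sigma\|_{t'}+|S|)\big). \tag{6.3}$$

Put $y=\ell(Z)/(E:S)$. By Proposition 4.4 ii), $|y|\le e^{C\sqrt n}$. Hence $y_0=n^52^{-J}y$ lies in $[-1,1]$. By the choice of $\Phi$ and $S_c$, gate $0$ emits $y_0S_0\mathsf h_{t_+}$, with an error at most $bG_0^{o(1)}|S_0|$. Note that $b=L_1^{-15/16}$.

Suppose that gate $j-1$ emits $y_{j-1}S_{j-1}\mathsf h_{t_+}$, where $|y_{j-1}|\le1$, with an error at most $L_j^{-3/4}|S_{j-1}|$. By Lemma 2.5, gate $j$ receives $y_{j-1}S_j^{\rm in}\mathsf h_{t_-}$ with an error at most $L_j^{-1/2}|S_j^{\rm in}|$. By Proposition 4.6 it emits $y_jS_j\mathsf h_{t_+}$, where
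$$y_j=2y_{j-1}^2-1,$$
with an error at most $L_j^{-1/3}|S_j|=L_{j+1}^{-5}|S_j|$. This closes the induction.

Thus $u$ is regular up to $t_n$. At that time $u-U_n=\mathcal D\Sigma'$, where, at scale $N_J$,
$$\|\Sigma'-y_JS_J\mathsf h_{t_+}\|_{t_+}\le L_J^{-1/3}|S_J|. \tag{6.4}$$
The map $y\mapsto2y^2-1$ doubles $\arccos y$, and $J\ge2$. Therefore
$$y_J=\cos\big(2^J\arcsin y_0\big)=\cos(n^5y)+O(e^{-cn}). \tag{6.5}$$

*Step 5: Conclusion.* Apply Lemma 2.6 to $u-U_{n+1}$ at scale $N_*$. The initial difference is the sum of the cycles with index greater than $n$. By Step 3 and (6.1), the hypotheses hold with $D=e^{C\sqrt n}$. The smallness of $U_{n+1}$ follows from $N_d/N_*\le N_0^{-2}$.

The conclusion of Lemma 2.6 is (6.2), at the time $4D^{10}N_*^{-2}$ of scale $1$. Hence (6.4) holds for all large $n$, for *every* Leray–Hopf solution, with some $y_J\in[-1,1]$.

At scale $1$ define
$$x_n=\frac{N_J^3\,e^{2t_n}}{(S_J)_{11}-(S_J)_{22}}\ \operatorname{Im}\Big[(1,-1,0)\cdot\widehat{(u-U_n)}\big(t_n,(1,1,0)\big)\Big],$$
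with $x_n=0$ if $\mathcal U$ or $U_n$ does not exist up to $t_n$. This is a measurable function of $W|_{[0,t_n]}$ and of the original solution at time $t_n$. Whenever (6.4) holds, $x_n=y_J+O(e^{-c\sqrt n})$.

Now use (6.4) for cycle $n+1$. It gives (6.2) at the time $t_{n+1}$, with
$$\Sigma=x_{n+1}S\mathsf h_{t'}+O(e^{-c\sqrt n}|S|).$$
Run Step 4 again from this time. By (6.3), the properties of $\ell$ and the choice of $\alpha$,
$$y=x_{n+1}+\zeta_n+O(e^{-c\sqrt n}).$$
Together with (6.5), this gives $x_n=\cos\big(n^5(x_{n+1}+\zeta_n)\big)+O(e^{-c\sqrt n})$, which proves (3.1). ∎
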